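\documentclass[12pt, DIV=15]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\pr}{\operatorname{pr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Anti-classification for polynomial vector fields and generic finite-parameter families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every closed manifold of dimension at least $7$ carries an open set of finite-parameter families of vector fields in which orbital topological equivalence is not a Borel relation. The same holds on a single straight line in the space of polynomial vector fields on $\bbR^7$, both globally and for germs at an isolated singular point. In higher dimensions, such families contain the homeomorphism problem for compact subsets of any prescribed cube. This gives positive answers, in dimensions at least $7$, to the two questions that Goncharuk \cite{Gon} posed for surfaces.
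\end{abstract}

\section{Introduction}

Much of the qualitative theory of differential equations consists of classification theorems. A hyperbolic singular point is determined, up to topological equivalence, by the dimension of its stable manifold. Singular points of codimension one and two were classified by F.~Takens \cite{Tak74}. The guiding principle of the subject is to study the systems that cannot be avoided in generic finite-parameter families, and to disregard degeneracies of infinite codimension.

This program has known limits. V.~Arnold \cite{Arn} proved that the topological classification of singular points is algebraically unsolvable, and Yu.~Ilyashenko \cite{Il} proved that it is analytically unsolvable. Takens \cite{Tak73} found a jet none of whose finite extensions determines the topological type of the singular point. These results leave room for a classification by invariants that are Borel functions of the vector field.

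Descriptive set theory provides much stronger obstructions. M.~Foreman, D.~Rudolph and B.~Weiss \cite{FRW} proved that isomorphism of ergodic transformations is not a Borel relation. M.~Foreman and A.~Gorodetski \cite{FG} proved the same for topological conjugacy of $C^\infty$ diffeomorphisms in dimension at least $5$, and announced it in all dimensions. B.~Peng \cite{Peng} showed that in dimension at least $2$ this relation is not classifiable by countable structures. The examples for diffeomorphisms are obtained by infinitely many independent $C^\infty$ surgeries, so they do not address polynomial systems or generic finite-parameter families.

The closest result to ours is due to N.~Goncharuk \cite{Gon}. She showed that flows on the two-torus have no complete Borel numerical invariant, and that this is visible both in an explicit analytic family and in generic $7$-parameter families. The obstruction there is the orbit relation of an irrational rotation, which is itself Borel. She asked whether orbital topological equivalence on a surface can fail to be Borel for analytic vector fields, and whether it can fail to be Borel in a generic finite-parameter family. We show that both things happen on every closed manifold of dimension at least $7$.

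\begin{definition}
Vector fields $v,v'$ on a manifold are \emph{orbitally topologically equivalent}, $v\sim v'$, if some homeomorphism of the manifold maps the oriented orbits of $v$ onto the oriented orbits of $v'$. For germs at $0\in\bbR^N$, we ask for such a homeomorphism between neighborhoods of $0$ that fixes $0$.
\end{definition}

A \emph{$p$-parameter family} on $M$ is a vector field $v_\alpha$ that depends on a parameter $\alpha$ in a closed ball $U\subset\bbR^p$ and is $C^\infty$ on $U\times M$. The space of families has the $C^\infty$ topology. Borel reductions are recalled in Sec.~\ref{sec-prelim}. We prove three theorems.

\begin{theorem}\label{th-main}
Let $M$ be a closed manifold of dimension $N\ge7$. For all sufficiently large $p$, there is a nonempty open set of $p$-parameter families on $M$ such that, for every family in this set, isomorphism of countable graphs is Borel reducible to the relation
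$$\{(\alpha,\alpha')\in U\times U\mid v_\alpha\sim v_{\alpha'}\}.$$
In particular, this subset of $\bbR^{2p}$ is not Borel. If $N\ge13$, we can also ensure that the relation is not classifiable by countable structures.
\end{theorem}

\begin{theorem}\label{th-poly}
For every $N\ge7$ there is a family $P_\mu=P+\mu P'$, $\mu\in\bbR$, of polynomial vector fields on $\bbR^N$, each vanishing only at the origin, for which the conclusions of Theorem \ref{th-main} hold. They hold both for equivalence on $\bbR^N$ and for equivalence of germs at the origin.
\end{theorem}

\begin{theorem}\label{th-an}
On every closed real-analytic manifold of dimension $N\ge7$, orbital topological equivalence is not Borel on some finite-dimensional space of real-analytic vector fields. On the torus $T^N$, one can take the space of trigonometric polynomial vector fields of a sufficiently high fixed degree.
\end{theorem}

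Thus these families have no complete Borel invariants, even if the invariants are allowed to be compared by an arbitrary Borel equivalence relation instead of equality.

\begin{remark}
The germs used in the proof are finitely determined. There is a number $J$ such that each of them is equivalent to every smooth germ with the same $J$-jet (Theorem \ref{th-family}). So the local classification problem studied in \cite{Arn,Il} is not Borel even among the jets of a fixed order that do determine the topological type.
\end{remark}

\begin{remark}
As in \cite{Gon}, genericity means that the phenomenon survives all small perturbations of the family. The definition of equivalence in \cite{Gon} requires the homeomorphism to be homotopic to the identity. Theorems \ref{th-main} and \ref{th-an} hold with this definition as well.
\end{remark}

Here is the idea of the proof. The orbits of $P_\mu$ that tend to the origin form a funnel. Inside it, the flow rotates rapidly with several frequencies, one of which is proportional to $\mu$. In the absence of resonances, the section of the funnel would be a ball. Each very close resonance pushes a thin bundle of orbits out of the funnel and makes a deep narrow dent in this ball. The position of the dent is determined by the direction of the resonant integer vector. By choosing the single number $\mu$, we make the dents accumulate on a prescribed compact set. The topology of the flow remembers this set, but it forgets the frequencies and the order in which the dents were made.

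Several ingredients are borrowed. Coding an object by a sequence of small features that accumulate on a compact set is common in anti-classification proofs \cite{Hj,FG}. Sections of integral funnels were studied by C.~Pugh \cite{Pugh}. O.~Bournez and A.~Pouly \cite{BP} stored infinite data in finitely many real numbers in order to control one solution of a polynomial equation. We also use classical second-order averaging, the wave operator argument of E.~Nelson \cite{Nel}, and the extension trick of V.~Klee \cite{Klee}.

Our method does not reach surfaces, and we leave the following questions open.

\emph{What is the smallest dimension in which orbital topological equivalence is not Borel on an open set of finite-parameter families?}

\emph{Does Theorem \ref{th-main} hold for topological conjugacy of diffeomorphisms?}

\section{Preliminaries: Borel reduction and extension of homeomorphisms}
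\label{sec-prelim}

\begin{definition}
Let $E$ and $F$ be equivalence relations on Polish spaces $X$ and $Y$. We say that $E$ is \emph{Borel reducible} to $F$ if there is a Borel map $f\colon X\to Y$ such that $x\mathrel Ex'$ holds exactly when $f(x)\mathrel Ff(x')$. We say that $E$ is \emph{classifiable by countable structures} if it is Borel reducible to isomorphism of countable graphs.
\end{definition}

If $E$ is Borel reducible to $F$ and $F$ is Borel, then $E$ is Borel. The same is true for classifiability by countable structures.

Let $\mathcal C\subset[0,1]$ be the middle-third Cantor set. Let $\cK_d$ be the space of nonempty compact subsets of $\mathcal C\times[0,1]^{d-1}\subset\bbR^d$, with the Hausdorff metric. We write $K\cong K'$ if $K$ and $K'$ are homeomorphic. We use the following known results.
\begin{itemize}
\item Isomorphism of countable graphs is not Borel \cite{FS}.
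\item It is Borel reducible to $\cong$ on $\cK_1$ \cite{CG}, hence on every $\cK_d$.
\item Homeomorphism of compact subsets of the square is not classifiable by countable structures \cite{ChG}; see also \cite{Hj}. Hence neither is $\cong$ on $\cK_3$.
\end{itemize}
Therefore Theorem \ref{th-poly} follows from the cases $d=1$ and $d=3$ of the next statement.

\begin{theorem}\label{th-family}
Let $d\ge1$ and $N\ge3d+4$. There exist polynomial vector fields $P_\mu=P+\mu P'$ on $\bbR^N$ that vanish only at $0$, an integer $J$, and a Borel map $\mu\colon\cK_d\to[1,2]$ such that for all $K,K'\in\cK_d$ the following holds.
\begin{enumerate}
\item[(a)] $P_{\mu(K)}\sim P_{\mu(K')}$ on $\bbR^N$ if and only if $K\cong K'$.
\item[(b)] Let $v,v'$ be smooth germs at $0$ with the same $J$-jets as $P_{\mu(K)},P_{\mu(K')}$. Then $v\sim v'$ if and only if $K\cong K'$.
\end{enumerate}
\end{theorem}

The proof occupies Sections \ref{sec-constr}--\ref{sec-suff}. It uses two facts from topology.

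\begin{lemma}[Pe\l czy\'nski \cite{Pel}]\label{lem-pel}
Let $Y,Y'$ be infinite compact metric spaces in which isolated points are dense. Every homeomorphism between their sets of non-isolated points extends to a homeomorphism $Y\to Y'$.
\end{lemma}
\begin{proof}
Enumerate the isolated points and match them back and forth. At step $j$, take the first unmatched isolated point $y$ on the current side and a non-isolated point $\bar y$ nearest to it. Match $y$ with an unmatched isolated point on the other side within $1/j$ of the point corresponding to $\bar y$. The resulting bijection is continuous.
\end{proof}

The second fact is the topological disc theorem, a standard consequence of Kirby's stable homeomorphism theorem \cite{Kir}.

\begin{proposition}\label{prop-disc}
Let $n\ge5$, let $e,e'\colon\bbR^n\to\bbR^n$ be orientation-preserving topological embeddings, and let $S\subset\bbR^n$ be compact. Then there is a compactly supported homeomorphism $h$ of $\bbR^n$ with $h\circ e=e'$ on $S$.
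\end{proposition}

\section{Construction of the family $P_\mu$}
\label{sec-constr}

\subsection*{The vector fields}
Fix $d\ge 1$ and $N\ge3d+4$, and put $m=d+1$. Write a point of $\bbR^N$ as $(x,w)$, where $w\in\bbR$ and
$$x=(z,y),\qquad z=(z_0,\dots,z_m)\in\bbC^{m+1},\qquad y\in\bbR^{N-2m-3}.$$
For $d=1$, $N=7$, the variable $y$ is absent. Put $r=|x|$ and $s=|(x,w)|$. Let
$$\omega_j=2^{j/m}\quad(0\le j<m),\qquad \omega_m=-\mu,\qquad
\Omega x=\left(\tfrac i2\omega_0z_0,\dots,\tfrac i2\omega_mz_m,0\right).$$
The operator $\Omega$ is skew-symmetric. Define
\begin{gather*}
Q=z_0^2+\dots+z_m^2,\qquad \Delta=r^2+r^4+w^2,\qquad
g=\Re\frac{(w-ir^2)\,Q}{\Delta-Q},\\
f=\tfrac18w^{2B-3}r^2(r^2-5w),\qquad W=w^{2B}+r^{2B'}.
\end{gather*}
Let $V_\mu$ be the rational vector field
\begin{equation}\label{eq-V}
\dot x=\Omega x+(f+w^Ag)\,x,\qquad \dot w=-W,
\end{equation}
and put $P_\mu=|\Delta-Q|^2V_\mu$. This field is polynomial, and it is affine in $\mu$. Since $|\Delta-Q|\ge r^4+w^2$, it satisfies $\dot w<0$ everywhere except at the origin.

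The exponents are chosen as follows. Lemma \ref{lem-robust} provides an integer $L\ge2$ that depends only on $N$. We then choose integers
$$b\ \text{(odd)},\qquad A,\qquad B',\qquad J$$
in this order, each sufficiently large in terms of $N$, $L$ and the preceding ones, and we put $B=A-(b-3)/2$. In particular, $J\ge\deg P_\mu$. None of these numbers depends on $K$.

The letters $c,C$ denote positive constants. Unless stated otherwise, they may depend on all these choices, on $K$ and on the germ under consideration, but not on the point or on the indices $k,l,n$. We write $u\asymp v$ if $cv\le u\le Cv$. The symbol $O_1(h)$ denotes a function that is $O(h)$ together with its first derivatives in $x$ (or in the rescaled variable $X$ introduced later).

\subsection*{The parameter $\mu(K)$}
By the Kuratowski--Ryll-Nardzewski selection theorem, there are Borel maps $K\mapsto\xi_n(K)\in K$, $n\ge1$, such that every tail of the sequence $\xi_n(K)$ is dense in $K$. The first coordinate of $\xi_n(K)$ lies in one of the $2^n$ intervals of length $3^{-n}$ from the construction of $\mathcal C$. Replace this coordinate by the midpoint of that interval, and call the resulting point $a_n(K)$. The first coordinate of $a_n(K)$ is the center of a gap of $\mathcal C$ of length $3^{-n-1}$. The set of limit points of the sequence $a_n(K)$ is $K$.

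The union of $\mathcal C$ and the centers of its gaps is a zero-dimensional compact set. Fix an embedding of it into $\mathcal C$. Applying this embedding to the first coordinate, we turn $K\cup\{a_n(K)\}_{n\ge1}$ into a set $\hat K\in\cK_d$. The map $K\mapsto\hat K$ is Borel. Isolated points are dense in $\hat K$, and the non-isolated points form a copy of $K$. By Lemma \ref{lem-pel},
\begin{equation}\label{eq-hat}
K\cong K'\iff\hat K\cong\hat K'.
\end{equation}
From now on, $a_n=a_n(\hat K)$ and $\eps_n=3^{-n}/20$.

For $k\in\bbZ^{m+1}$, put $|k|=\sum|k_j|$ and $\nu_k=\sum k_j\omega_j$. Put $\sigma=m(2m+1)$ and $d'=N-d-4\ge2d$. Let $\pr\colon\bbR^{d'}\to\bbR^d$ be the projection to the first $d$ coordinates.

\begin{lemma}\label{lem-mu}
Let $b\ge\sigma$. There is a Borel map $K\mapsto\mu(K)\in[1,2]$ with the following property. For $\mu=\mu(K)$, there are primitive vectors $k^n\in\bbZ^{m+1}$, $n\ge1$, with positive entries and $q_n:=|k^n|\ge3^{2^n}$, such that:
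\begin{enumerate}
\item[(a)] the points $c_n=\bigl(\log(k^n_1/k^n_0),\dots,\log(k^n_m/k^n_0),0,\dots,0\bigr)\in\bbR^{d'}$ form a bounded sequence, $|\pr c_n-a_n|\le\eps_n$, and $\pr$ maps the set $\Lambda$ of limit points of this sequence homeomorphically onto $\hat K$;
\item[(b)] $\nu_{k^n}\asymp q_n^{-b-m}/n$; in particular, $\nu_{k^n}>0$;
\item[(c)] $|\nu_k|\ge c|k|^{-\sigma}$ if $k\in\bbZ^{m+1}$ is not a multiple of any $k^n$.
\end{enumerate}
Consequently, $|\nu_k|\ge c|k|^{-b-m-1}$ for all $k\neq0$.
\end{lemma}
\begin{proof}
Put $\lambda(k)=\sum_{j<m}k_j\omega_j$. For $k_m\ne0$, put $\mu_k=\lambda(k)/k_m$, so that $\nu_k=k_m(\mu_k-\mu)$. If $(k_0,\dots,k_{m-1})\ne0$, then $\lambda(k)$ is a nonzero algebraic integer in a field of degree $m$, and its conjugates have modulus at most $2|k|$. Hence $|\lambda(k)|\ge(2|k|)^{1-m}$. Applying this to $k'_mk-k_mk'$, we get
\begin{equation}\label{eq-liouv}
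|\mu_k-\mu_{k'}|\ge(4|k||k'|)^{-m}\qquad\text{if $k,k'$ are not proportional.}
\end{equation}

Start with the auxiliary vector $k^0=(2,0,\dots,0,1)$, so $q_0=3$. Once $k^n$ is defined, put
$$\mu_n=\mu_{k^n},\qquad\ell_n=\frac{q_n^{-b-m-1}}{n+1},\qquad I_n=[\mu_n-2\ell_n,\ \mu_n-\ell_n].$$
Then $I_0\subset[1,2]$. Suppose that $I_{n-1}\subset[1,2]$ is defined, and let $\mu^*$ be its midpoint. Consider the real vector $t=(1,e^{a_{n,1}},\dots,e^{a_{n,d}},t_m)$, where $t_m=\lambda(t)/\mu^*$. Its entries are bounded above and below by positive constants that depend only on $d$. Take the integer parts of the entries of $C_*t/\ell_{n-1}$, divide them by their greatest common divisor, and call the result $k^n$. If $C_*=C_*(d)$ is large, then
$$|\mu_n-\mu^*|\le\ell_{n-1}/4,\qquad|\pr c_n-a_n|\le\ell_{n-1}\le\eps_n,\qquad q_n\le C/\ell_{n-1}.$$
Since $0<|\mu_n-\mu_{n-1}|\le2\ell_{n-1}$ and $b\ge5m$, inequality \eqref{eq-liouv} gives $q_n\ge q_{n-1}^4/8\ge q_{n-1}^2$. Thus $\ell_n\le\ell_{n-1}/8$ and $I_n\subset I_{n-1}$.

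Let $\mu(K)$ be the common point of the intervals $I_n$. It is a Borel function of $K$. The $m$-th coordinate of $c_n$ differs from $\log\bigl((1+\sum_{j=1}^d\omega_je^{a_{n,j}})/\mu\bigr)$ by $o(1)$. So $\Lambda$ is the graph of a continuous function over $\hat K$, which proves (a). Since $k^n_m\asymp q_n$ and $\mu_n-\mu\asymp\ell_n$, we get (b).

Statement (c) is clear if $k_m=0$ or if $k$ is a multiple of $k^0$. Otherwise, let $n\ge0$ be the least index with $4\ell_n\le(4|k|q_n)^{-m}$. By \eqref{eq-liouv},
$$|\nu_k|\ge|\mu_k-\mu_n|-2\ell_n\ge\tfrac12(4|k|q_n)^{-m}.$$
If $n=0$, we are done. If $n>0$, minimality gives $\ell_{n-1}^{1/2}\ge\ell_{n-1}q_{n-1}^m>\frac14(4|k|)^{-m}$. Hence $q_n\le C/\ell_{n-1}\le C|k|^{2m}$, and (c) follows.
\end{proof}

We say that a smooth germ $v$ has \emph{type $K$} if its $J$-jet at $0$ equals that of $P_{\mu(K)}$. The vectors $lk^n$, where $l,n\ge1$, are called \emph{resonant}.

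\section{Normal form}

For nonzero $k\in\bbZ_{\ge0}^{m+1}$, put
$$\varphi_k=\frac{|k|!}{k_0!\cdots k_m!}\prod_{j=0}^m\zeta_j^{k_j},\qquad\text{where }\zeta_j=\frac{z_j^2}{\Delta}.$$
Then $Q/(\Delta-Q)=\sum_k\varphi_k$ outside the origin. Since $\Delta\ge r^2(1+2|w|)$, for $|w|\le1$ we have
\begin{equation}\label{eq-zeta}
\sum_j|\zeta_j|\le e^{-|w|},\qquad|\varphi_k|\le e^{-|k||w|}.
\end{equation}
We will also use the elementary bound
\begin{equation}\label{eq-sum}
\sum_k|k|^ae^{-|k||w|}\le C_a|w|^{-a-m-1}\qquad(a\ge0,\ 0<|w|\le1).
\end{equation}
Define
$$D=\sum_k\frac{|\varphi_k|^2}{\nu_k},\qquad\Gamma=\frac{r^2(r^2-5w)}{8w^3}+w^{b-2}r^2D.$$
These functions are invariant under the torus $T^{m+1}$ that rotates the coordinates $z_j$.

\begin{lemma}\label{lem-nf}
Let $v$ be a germ of type $K$. Then $\dot w<0$ in a punctured neighborhood of $0$, so the orbits there are graphs $x=x(w)$. After a local $C^2$ change of coordinates that preserves $w$ and is tangent to the identity at $0$, these graphs satisfy the following near $0$.
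\begin{enumerate}
\item[(a)] In the region $r^2\le16|w|$,
$$-\frac{dx}{dw}=w^{-2B}\Omega x+\Gamma(x,w)\,x+O_1(|w|^L).$$
\item[(b)] At points with $r\neq0$, we have $-dr/dw\ge-Cs^2$ if $r^2\ge6w\ge0$, and $-dr/dw\le Cs^2$ if $w\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Divide $v$ by $|\Delta-Q|^2\ge cs^8$. This does not change the orbits, and it gives the field $V_\mu+O_1(s^{J-16})$. Since $W\ge cs^{2B'}$ and $J$ is large, this field satisfies $-\dot w\ge W/2$ near $0$.

\textbf{Cohomological equations.}
Call a smooth function on $\{0<s\le1\}$ \emph{tempered} if each of its partial derivatives is bounded by a constant times a power of $1/s$. Tempered functions form an algebra that is closed under differentiation and contains $g$.

Let $\partial_\Omega$ be the derivative along $\Omega x$, and let $E=x\cdot\partial_x$. For a tempered function $h$, let $h_k$ be its Fourier components with respect to the torus action, and let $\langle h\rangle=h_0$. Then $\partial_\Omega h_k=\frac i2\nu_kh_k$. On each sphere $s=\mathrm{const}$, integration by parts bounds the derivatives of order $j$ of $h_k$ by $C|k|^{-j'}$ times the derivatives of $h$ of order at most $j+j'$, for every $j'$. By Lemma \ref{lem-mu}, the equation $\partial_\Omega\psi=h-\langle h\rangle$ therefore has the tempered solution $\sum_{k\ne0}2h_k/(i\nu_k)$. The exponents in its bounds depend only on $N$, $b$ and the exponents for $h$.

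Since $\langle g\rangle=0$, we obtain tempered functions $\psi_1,\psi_2$ with
$$\partial_\Omega\psi_1=g,\qquad\partial_\Omega\psi_2=\langle gE\psi_1\rangle-gE\psi_1.$$
Let us compute the average. Put $a=w-ir^2$. We have $\partial_\Omega\varphi_k=i\nu_k\varphi_k$ and $E\varphi_k=e_k\varphi_k$, where $e_k$ is a real torus-invariant function. So
$$g=\Re\sum_ka\varphi_k,\qquad E\psi_1=\Re\sum_k\frac{(Ea+e_ka)\varphi_k}{i\nu_k}.$$
The products $\varphi_k\varphi_{k'}$ have zero average, and so do the products $\bar\varphi_k\varphi_{k'}$ with $k\ne k'$. Therefore
$$\langle gE\psi_1\rangle=\frac12\sum_k\frac{\Im(\bar a\,Ea)\,|\varphi_k|^2}{\nu_k}=-wr^2D.$$
Choose $\kappa$ so that $g$, $\psi_1$, $\psi_2$, $wr^2D$ and their derivatives of order at most $2$ are $O(s^{-\kappa})$. The number $\kappa$ depends only on $N$ and $b$, so we may assume that $A$ is much larger than $L+2\kappa$.

\textbf{Change of coordinates.}
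Put $\psi=w^A\psi_1+w^{2A}\psi_2$ and $\tilde x=e^{-\psi}x$. The map $(x,w)\mapsto(\tilde x,w)$ is a local $C^2$ diffeomorphism tangent to the identity. The derivative of $\psi$ along $V_\mu$ is $\partial_\Omega\psi+(f+w^Ag)E\psi-W\partial_w\psi$. Substituting the equations for $\psi_1$ and $\psi_2$, we get
\begin{equation}\label{eq-nf}
\dot{\tilde x}=\Omega\tilde x+\bigl(f+w^{2A+1}r^2D+\cE\bigr)\tilde x+O_1(s^{J-16}),
\end{equation}
where the bracket is evaluated at $(x,w)$, and
$$\cE=-w^{3A}gE\psi_2-fE\psi+W\partial_w\psi.$$
Note that $f+w^{2A+1}r^2D=w^{2B}\Gamma$. Since $A\ge B$, we have $|\cE|\le CW|w|^{A-3-2\kappa}$.

\textbf{Proof of (a).}
In this region $|w|\le s\le C|w|^{1/2}$. For large $B'$ and $J$ we have
$$-\dot w=w^{2B}+O_1(|w|^{B'-1}),\qquad w^{-2B}\cE=O_1(|w|^{A-3-2\kappa}).$$
Also, $x-\tilde x=O_1(|w|^{A-\kappa})$, and the $x$-derivatives of $\Gamma$ of order at most $2$ are $O(|w|^{-3-\kappa})$. Thus $\Gamma(x,w)-\Gamma(\tilde x,w)=O_1(|w|^{A-3-2\kappa})$. Dividing \eqref{eq-nf} by $-\dot w$ gives (a).

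\textbf{Proof of (b).}
Write $D=D_1+D_2$, where $D_1\ge0$ is the sum over resonant $k$. By Lemma \ref{lem-mu}(c), \eqref{eq-zeta} and \eqref{eq-sum}, we have $|D_2|\le C|w|^{-\sigma-m-1}$. For large $b$ this gives $|w^{2A+1}r^2D_2|\le CWs^2$. Since $\Omega$ is skew-symmetric, \eqref{eq-nf} implies
$$\dot{\tilde r}=(f+w^{2A+1}r^2D_1)\,\tilde r+O(Ws^2),\qquad\tilde r=|\tilde x|.$$
The bracket is nonnegative if $r^2\ge5w\ge0$, and nonpositive if $w\le0$. It remains to divide by $-\dot w\ge W/2$ and to note that $\tilde r/r\to1$ at the origin.
\end{proof}

\section{The funnel of the singular point}

\subsection*{The model equation}
In the coordinates of Lemma \ref{lem-nf}, for $w>0$ put
\begin{equation}\label{eq-X}
x=\sqrt w\,e^{\theta(w)\Omega}X,\qquad\theta'(w)=-w^{-2B},\qquad w=e^{-\tau},\qquad\rho=|X|.
\end{equation}
For $\rho\le4$, the equation of Lemma \ref{lem-nf}(a) becomes
\begin{equation}\label{eq-resc}
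\frac{dX}{d\tau}=\Bigl(F_0(\rho)+w^b\rho^2\sum_k\frac{|\varphi_k|^2}{\nu_k}\Bigr)X+O_1(w^L),\qquad
F_0(\rho)=\frac{(\rho^2-1)(\rho^2-4)}8.
\end{equation}
Here $\varphi_k$ is evaluated at $(\sqrt wX,w)$. Denoting the coordinates of $X$ again by $(z,y)$, we have
\begin{equation}\label{eq-beta}
|\varphi_k|=\beta_k(X)\,\bigl(1+w(\rho^2+\rho^{-2})\bigr)^{-|k|},\qquad
\beta_k(X)=\frac{|k|!}{k_0!\cdots k_m!}\prod_j\Bigl(\frac{|z_j|}{\rho}\Bigr)^{2k_j}\le1.
\end{equation}

On the open set where all $z_j\ne0$, define
$$\pi(X)=\Bigl(\log\frac{|z_1|^2}{|z_0|^2},\dots,\log\frac{|z_m|^2}{|z_0|^2},\frac{y}{|z|}\Bigr)\in\bbR^{d'}.$$
The map $(\rho,\pi,\arg z)$ identifies this set with $(0,\infty)\times\bbR^{d'}\times T^{m+1}$.

Let $B_n\subset\bbR^{d'}$ be the closed ball with center $c_n$ and radius $\eps_n$. By Lemma \ref{lem-mu}(a), the first coordinates of the doubled balls $2B_n$ lie in distinct gaps of $\mathcal C$. So these balls are disjoint from each other and from $\Lambda$, and they accumulate exactly on $\Lambda$.

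Fix a smooth nonincreasing function $\chi$ that equals $1$ on $[0,\frac12]$, is positive on $[0,1)$, and vanishes on $[1,\infty)$. Put $\chi_n(X)=\chi(|\pi(X)-c_n|/\eps_n)$, extended by zero where $\pi$ is undefined. Define
$$\Pi_n(X,\tau)=\chi_n(X)\,w^b\rho^2\sum_{l\ge1}\frac{|\varphi_{lk^n}|^2}{l\,\nu_{k^n}},\qquad F=F_0+\sum_n\Pi_n.$$
The term $\Pi_n\ge0$ is the outward push created by the $n$-th resonance. On each ray, at most one of these terms is nonzero.

\begin{lemma}\label{lem-est}
There is a number $\kappa_0$ that depends only on $N$, and not on $b$, such that the following holds for $\rho\le4$ and $\tau\ge0$.
\begin{enumerate}
\item[(a)] For fixed $\rho>0$ and $\tau$, the function $\Pi_n$ depends only on $\pi(X)$. It strictly decreases to zero along each radius of $B_n$.
\item[(b)] $\Pi_n+|\rho\,\partial_\rho\Pi_n|\le Cn(q_nw)^be^{-q_nw}$.
\item[(c)] $\Pi_n\ge cn$ if $\pi(X)=c_n$, $\frac12\le\rho\le3$ and $1\le q_nw\le e$.
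\item[(d)] The field $FX$ is $C^2$ in $X$, with $C^2$ norm $O(w^{-\kappa_0})$.
\item[(e)] If $b\ge L+\kappa_0$, the right-hand side of \eqref{eq-resc} equals $FX+O_1(w^L)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\pi(X)=(u_1,\dots,u_m,u'')$. Then
$$\log\beta_k=\mathrm{const}+\sum_{j=1}^mk_ju_j-|k|\log\Bigl(1+\sum_{j=1}^me^{u_j}\Bigr)-|k|\log(1+|u''|^2).$$
Let $k=lk^n$. The part that depends on $(u_1,\dots,u_m)$ is strictly concave, with its maximum at $u_j=\log(k_j/k_0)$. So $\beta_k$ strictly decreases along each ray from $c_n$, which proves (a). Since the points $c_n$ are bounded, the Hessian of $\log\beta_k$ is at most $-c|k|$ on $B_n$. As $9^n\le C|k|^{1/2}$, we get
\begin{equation}\label{eq-tail}
|\varphi_k|\le e^{-c|k|9^{-n}}\le C|k|^{-b-m-2}\qquad\text{where }\chi_n\neq1.
\end{equation}
All entries of $k$ are comparable to $|k|$. By Stirling's formula, the maximal value of $\beta_k^2$, attained at $c_n$, is $\asymp|k|^{-m}$.

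The term with $l=1$ now gives (c), by \eqref{eq-beta} and Lemma \ref{lem-mu}(b). To prove (b), put $\delta=w(\rho^2+\rho^{-2})$. Then $\delta\ge2w$ and $|\rho\,\partial_\rho\delta|\le2\delta$. Hence both $(1+\delta)^{-2|k|}$ and its image under $\rho\,\partial_\rho$ have modulus at most $4(1+\delta)^{-|k|}\le4e^{-|k|w}$. So the left-hand side of (b) is at most
$$Cw^b\sum_{l\ge1}\frac{n\,q_n^{b+m}}{l}\,(lq_n)^{-m}e^{-lq_nw}\le Cn(q_nw)^be^{-q_nw}.$$

In the variable $X$ we have $\zeta_j=z_j^2/(\rho^2+w\rho^4+w)$. The derivatives of this function of order at most $2$ are $O(w^{-3})$. A derivative of $\varphi_k$ of order $j\le|k|$ with respect to $\zeta$ is bounded by $|k|^j(\sum_i|\zeta_i|)^{|k|-j}$. With \eqref{eq-zeta}, this gives
$$\|\varphi_k\|_{C^2}\le C|k|^2w^{-6}e^{-|k|w}\qquad\text{for all }k.$$
The field $\chi_n\rho^2X$ is homogeneous of degree $3$ and smooth outside the origin. So it is $C^2$, with norm $O(9^n)=O(q_n)$. Since $|\nu_k|^{-1}\le C|k|^{b+m+1}$, estimate \eqref{eq-sum} yields
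$$\Bigl\|\sum_n\Pi_nX\Bigr\|_{C^2}\le Cw^{b-12}\sum_k|k|^{b+m+6}e^{-|k|w}\le Cw^{-2m-19}.$$

Two kinds of terms of \eqref{eq-resc} are omitted in $FX$. The first are the terms with nonresonant $k$, for which $|\nu_k|^{-1}\le C|k|^\sigma$. The second are the resonant terms multiplied by $1-\chi_n$. For these, \eqref{eq-tail} shows that the $C^1$ norm of $(1-\chi_n)\rho^2|\varphi_k|^2X/\nu_k$ is at most $C\|\varphi_k\|_{C^1}$. So the total $C^1$ norm of the omitted terms is at most
$$Cw^{b-12}\sum_k|k|^{\sigma+4}e^{-|k|w}\le Cw^{b-\sigma-m-17}.$$
Thus (d) and (e) hold for any $\kappa_0\ge\sigma+2m+19$.
\end{proof}

Fix a smooth function $0\le\eta(\rho)\le1$ that equals $1$ for $\rho\le3$ and vanishes for $\rho\ge3.5$. The \emph{model equation} is
\begin{equation}\label{eq-model}
\frac{dX}{d\tau}=\hat FX,\qquad\hat F=\eta F+1-\eta,\qquad X\in\bbR^{N-1},\quad\tau\ge0.
\end{equation}
It preserves every ray. Since $\hat F\ge1$ for $\rho\ge3$, a solution is bounded exactly when it never reaches $\rho=3$. Let $S_K$ be the set of initial values, at $\tau=0$, of the bounded solutions. This set is compact. The next lemma says that it is a ball with a sequence of dents.

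\begin{lemma}\label{lem-R}
We have $S_K=\{0\}\cup\{X\ne0\mid |X|\le R(X)\}$, where $R$ is constant on rays and equals $2$ outside $\bigcup_n\pi^{-1}(B_n)$. Over $B_n$, it is a positive continuous function of $u=\pi(X)$ that strictly increases to $2$ along each radius of $B_n$. Moreover, $R(c_n)\to0$.
\end{lemma}
\begin{proof}
On a ray outside $\bigcup\pi^{-1}(B_n)$, the equation for $\rho\le3$ is $\rho'=\rho F_0(\rho)$. Its solutions are bounded exactly when $\rho(0)\le2$.

Fix $n$. On a ray over $u\in B_n$, the equation is $\rho'=\rho(F_0+\Pi_n)$. By Lemma \ref{lem-est}(b), $\Pi_n$ and $\rho\,\partial_\rho\Pi_n$ tend to zero uniformly as $\tau\to\infty$. So there is $\tau_1$ such that for $\tau\ge\tau_1$ the right-hand side is negative at $\rho=3/2$ and strictly increasing in $\rho$ on a fixed neighborhood of $2$.

Say that a solution \emph{escapes} if it exceeds $3$ at some time, and that it is \emph{trapped} if it is below $3/2$ at some time $\tau\ge\tau_1$. These conditions exclude each other, and both are open in $(\rho(0),u)$. The first holds for $\rho(0)>2$, and the second holds for small $\rho(0)$. Any other solution stays in $[3/2,3]$ for $\tau\ge\tau_1$. It must then tend to $2$, because $F_0<0$ on $[3/2,2)$ and $F_0>0$ on $(2,3]$.

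For given $u$, at most one solution tends to $2$, since the distance between two such solutions would eventually increase. By connectedness, there is exactly one. Let $R(u)\in(0,2]$ be its initial value. Solutions below it are trapped, and solutions above it escape. Since both conditions are open, $R$ is continuous on $B_n$. It equals $2$ on $\partial B_n$.

Let $u,u'$ lie on one radius, with $u$ closer to $c_n$. Consider the solutions for $u$ and for $u'$ that start at $R(u')$. By Lemma \ref{lem-est}(a), the first is strictly above the second for $\tau>0$. So the first is not trapped. It cannot tend to $2$, since the distance between the two would eventually increase. Hence it escapes, and $R(u)<R(u')$.

Finally, fix $\rho(0)>0$ and take $u=c_n$. Comparison with $\rho'=\rho F_0$ shows that $\rho\ge1/2$ after a time that does not depend on $n$. Suppose that $n$ is large and the solution is bounded. By Lemma \ref{lem-est}(c), $\log\rho$ gains at least $cn-C$ during the unit time interval on which $1\le q_nw\le e$, while $\rho$ stays in $[1/2,3]$. This is impossible for large $n$. So $R(c_n)\to0$.
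\end{proof}

\subsection*{Removing the remainder}

\begin{lemma}\label{lem-robust}
There is an integer $L\ge2$ that depends only on $N$, and not on $b$, with the following property. Let $\cE=O_1(e^{-L\tau})$ be a vector field on $\bbR^{N-1}$ that depends continuously on $\tau\ge\tau_0$. Then some orientation-preserving homeomorphism of $\bbR^{N-1}$ maps $S_K$ onto the set of initial values, at $\tau_0$, of the bounded solutions of $dX/d\tau=\hat FX+\cE$.
\end{lemma}
\begin{proof}
Let $T_\tau$ be the flow map of \eqref{eq-model} from time $0$ to time $\tau$. We first show that
\begin{equation}\label{eq-flow}
\|DT_\tau\|+\|(DT_\tau)^{-1}\|+\|D^2T_\tau\|\le Ce^{L_0\tau},
\end{equation}
where the integer $L_0\ge1$ depends only on $N$. By Lemma \ref{lem-est}(b) and $q_n\ge3^{2^n}$,
$$\int_0^\tau\sup_{\rho\le4}\bigl(\Pi_n+|\rho\,\partial_\rho\Pi_n|\bigr)\,d\tau'\le Cn\min(1,e^\tau/q_n)\le C\log(2+\tau)\le\tau+C,$$
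uniformly in $n$. For a solution on a given ray, choose an orthonormal basis whose first vector points along this ray. The matrix of the variational equation has diagonal entries $\hat F+\rho\,\partial_\rho\hat F,\hat F,\dots,\hat F$. Its other nonzero entries lie in the first row and are $O(e^{\kappa_0\tau})$. The moduli of the diagonal entries have integrals over $[0,\tau]$ at most $C_0\tau+C$, where $C_0$ is an absolute constant. Solving this triangular system gives the bounds on $DT_\tau$ and its inverse. Variation of constants and Lemma \ref{lem-est}(d) then give the bound on $D^2T_\tau$.

Put $L=4L_0+1$. For a solution $X(\tau)$ of the perturbed equation, let $Y(\tau)=T_\tau^{-1}(X(\tau))$. Then
$$\frac{dY}{d\tau}=(DT_\tau(Y))^{-1}\,\cE(T_\tau(Y),\tau).$$
By \eqref{eq-flow}, the right-hand side has $C^1$ norm $O(e^{-(L_0+1)\tau})$ on $\bbR^{N-1}$. So the maps $Y(\tau_0)\mapsto Y(\tau)$ are uniformly bi-Lipschitz and converge uniformly to a map $Y(\tau_0)\mapsto Y_\infty$. The limit is bi-Lipschitz and at bounded distance from the identity, so it is an orientation-preserving homeomorphism. Moreover,
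$$|X(\tau)-T_\tau(Y_\infty)|\le Ce^{L_0\tau}|Y(\tau)-Y_\infty|\le Ce^{-\tau}.$$
Thus $X(\tau)$ is bounded if and only if $Y_\infty\in S_K$. The required homeomorphism is $Y_\infty\mapsto X(\tau_0)$.
\end{proof}

We say that a nonsingular orbit \emph{enters} the origin if it tends to $0$ in forward time, and \emph{leaves} the origin if it tends to $0$ in backward time. For germs, we identify such orbits if they have a common tail.

\begin{proposition}\label{prop-funnel}
Let $v$ be a germ of type $K$.
\begin{enumerate}
\item[(a)] For every small $w_0>0$, there is an orientation-preserving embedding $e$ of $\bbR^{N-1}$ into the disc $\{w=w_0,\ r\le5\sqrt{w_0}\}$ such that the orbits entering the origin are exactly the orbits through $e(S_K)$. Below the level $w_0$, they satisfy $r\le5\sqrt w$.
\item[(b)] Exactly one orbit leaves the origin.
\end{enumerate}
\end{proposition}
\begin{proof}
We work in the coordinates of Lemma \ref{lem-nf}.

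(a) By Lemma \ref{lem-est}(e), the orbits in $\{\rho\le3\}$ solve $dX/d\tau=\hat FX+\cE$, where $\cE=O_1(e^{-L\tau})$. We multiply $\cE$ by $\eta$ to define it on all of $\bbR^{N-1}$. Let $\tau_0=-\log w_0$ be so large that $d\rho/d\tau\ge1$ for $\rho\ge3$, $\tau\ge\tau_0$. Then the bounded solutions stay in $\{\rho<3\}$, and so they are orbits of $v$ that enter the origin.

Conversely, let an orbit enter the origin. Along it, $w$ decreases to $0$. Suppose that $r(w_1)^2\ge9w_1$ for some sufficiently small $w_1$. As long as $r^2\ge6w$, Lemma \ref{lem-nf}(b) gives $-dr/dw\ge-Cr$, and hence $r(w)^2\ge9w_1e^{-2Cw_1}\ge8w_1$. So this inequality persists for all $w\in(0,w_1)$, which is impossible. Thus $\rho<3$ for all small $w$. Orbits cross $\{\rho=3\}$ only outwards, so the orbit extends backwards in $\{\rho<3\}$ to the level $w_0$. It is therefore a bounded solution.

To obtain $e$, take the homeomorphism of Lemma \ref{lem-robust}, follow it by a radial homeomorphism $\bbR^{N-1}\to\{\rho<4\}$ that fixes $\{\rho\le3\}$ pointwise, and return to the original coordinates.

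(b) Put $t=-w\ge0$. Lemma \ref{lem-nf}(b) gives $dr/dt\le C(r+t^2)$ near the origin. By Gronwall's inequality, $r(t)\le C(r(0)+t^3)$ on a fixed interval $[0,t_0]$, provided that $r(0)$ is small. Take the orbits through points $(x_j,0)$ with $x_j\ne0$, $x_j\to0$. A limit point of their intersections with $\{t=t_0\}$ lies on an orbit with $r\le Ct^3$, and this orbit leaves the origin.

The same estimate shows that every orbit leaving the origin satisfies $r\le t^2$ for small $t$. In this region $\sum|\zeta_j|\le t^2$ and $\partial_x\zeta_j=O(1)$. So $D$ and $\partial_xD$ are bounded there, and so is $\partial_x(\Gamma x)$. Since $\Omega$ is skew-symmetric, Lemma \ref{lem-nf}(a) shows that any two such orbits satisfy $\frac d{dt}|x_1-x_2|^2\le C|x_1-x_2|^2$. As $|x_1-x_2|\to0$ for $t\to0$, they coincide.
\end{proof}

\section{Equivalent vector fields have homeomorphic compact sets}

\begin{lemma}\label{lem-nec}
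If germs $v,v'$ of types $K,K'$ are orbitally topologically equivalent, then $K\cong K'$.
\end{lemma}
\begin{proof}
An equivalence $H$ induces a bijection between the orbits that enter the origin. Apply Proposition \ref{prop-funnel} to $v'$ with a small level $w_0'$, and to $v$ with a much smaller level $w_0$. Map a point of $e(S_K)$ by $H$, and follow the orbit of $v'$ backwards to the level $w_0'$. This is a continuous bijection $e(S_K)\to e'(S_{K'})$. By compactness, $S_K\cong S_{K'}$. By invariance of domain, their boundaries in $\bbR^{N-1}$ are homeomorphic too. It remains to recover $K$ from the space $\partial S_K$.

Consider the cone
$$Z_K=\{0\}\cup\{X\mid\pi(X)\in\Lambda,\ 0<\rho\le2\}.$$
We claim that $Z_K$ is the closure of the set of points at which $\partial S_K$ is not locally connected. Near a point of $\partial S_K\setminus Z_K$, the function $R$ is continuous, because the balls $B_n$ accumulate only on $\Lambda$. So $\partial S_K$ is locally the graph of $R$, and it is locally connected there.

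Now let $\pi(X)\in\Lambda$ and $0<|X|<2$. Let $G_n$ be the part of $\partial S_K$ over the interior of $B_n$. By Lemma \ref{lem-R}, the sets $G_n$ are disjoint, and each is open and closed in $\partial S_K\cap\{0<\rho<2\}$. Since $R(c_n)\to0$, the function $R$ takes the value $|X|$ on $B_n$ for all large $n$. Hence every neighborhood of $X$ meets infinitely many sets $G_n$. So $X\in\partial S_K$, and $\partial S_K$ is not locally connected at $X$. The claim follows, and therefore $Z_K\cong Z_{K'}$.

The set $\Lambda\cong\hat K$ is disconnected, so removing the vertex disconnects $Z_K$. Removing any other point does not, because the radial segments that avoid this point have a connected dense union. So a homeomorphism $Z_K\to Z_{K'}$ preserves the vertex. It induces a homeomorphism
$$\hat K\times Y\to\hat K'\times Y,\qquad Y=T^{m+1}\times(0,2].$$
Since $Y$ is connected and isolated points are dense in $\hat K$, the open connected components of $\hat K\times Y$ are exactly the fibers over isolated points. The same holds for $\hat K'$, so these fibers are mapped to fibers. By density and continuity, every fiber is mapped into a fiber, and the same is true for the inverse map. Hence $\hat K\cong\hat K'$, and $K\cong K'$ by \eqref{eq-hat}.
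\end{proof}

\section{Vector fields with homeomorphic compact sets are equivalent}
\label{sec-suff}

Objects associated with $K'$ are marked with a prime.

\begin{lemma}\label{lem-amb}
If $K\cong K'$, then some orientation-preserving homeomorphism of $\bbR^{N-1}$ maps $S_K$ onto $S_{K'}$.
\end{lemma}
\begin{proof}
\textbf{Matching the centers.}
Let $\Lambda_+=\Lambda\cup\{c_n\}_{n\ge1}$. By \eqref{eq-hat}, Lemma \ref{lem-mu}(a) and Lemma \ref{lem-pel}, there is a homeomorphism $\Lambda_+\to\Lambda_+'$. It maps $c_n$ to $c'_{n'}$ for some permutation $n\mapsto n'$. We extend it to $\bbR^{d'}$ by Klee's trick.

Write $\bbR^{d'}=\bbR^d\times\bbR^{d'-d}$. Since $d'\ge2d$, there is a linear embedding $\iota\colon\bbR^d\to\bbR^{d'-d}$. Move each point $(p,t)\in\Lambda_+$ to its image $(p',t')$ in three steps:
$$(p,t)\mapsto(p,\iota p')\mapsto(p',\iota p')\mapsto(p',t').$$
The projection $\pr$ is injective on $\Lambda_+$ and on $\Lambda_+'$. So each step translates one component by a continuous function of the other component, defined on a compact set. Extend this function by constants to small disjoint balls around the isolated points of that set, with radii tending to zero. Then extend it to a compactly supported continuous function by Tietze's theorem.

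Next, replace the translation by a vector $a$ with the time-one map of the constant field $a$ multiplied by a fixed bump function that equals $1$ on a large ball. Each step becomes a compactly supported homeomorphism of $\bbR^{d'}$. Their composition $h_0$ extends the given homeomorphism, and it is a translation on the ball of some radius $\delta_n<\min(\eps_n,\eps_{n'})$ around each $c_n$.

\textbf{Matching the dents.}
Send $u\in B_n$ to the point on the same radius at distance
$$\delta_n\,\frac{R(u)-R(c_n)}{2-R(c_n)}$$
from $c_n$. By Lemma \ref{lem-R}, this is a homeomorphism of $B_n$ onto the concentric ball of radius $\delta_n$. Extend it to a radial homeomorphism of $2B_n$ that fixes the boundary. The balls $2B_n$ are disjoint and their diameters tend to zero, so these maps combine into a homeomorphism $\phi$ of $\bbR^{d'}$. Define $\phi'$ in the same way for $K'$, using the radius $\delta_n$ in $B'_{n'}$. Then $h_1=(\phi')^{-1}h_0\phi$ has compact support and maps $B_n$ onto $B'_{n'}$. On $B_n$ we have
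$$|R'\circ h_1-R|\le|R'(c'_{n'})-R(c_n)|,$$
and the right-hand side tends to zero as $n\to\infty$.

On each ray over $u\in B_n$, apply the piecewise linear homeomorphism that fixes $0$, sends $R(u)$ to $R'(h_1(u))$, and is the identity for $\rho\ge3$. For each $n$, this defines a homeomorphism of $\bbR^{N-1}$ that is the identity outside $\pi^{-1}(B_n)$. Its displacement tends to zero as $n\to\infty$. So these maps combine into one homeomorphism.

Follow it by the lift of $h_1$ that preserves $\rho$ and $\arg z$ and is the identity where some $z_j=0$. The composition maps $S_K$ onto $S_{K'}$. It is the identity on a nonempty open set, so it preserves orientation.
\end{proof}

Let $\Sigma\times I$ be either $\bbR^{N-1}\times\bbR$ or $S^{N-1}\times[-1,1]$, with coordinates $(x,w)$. Call a smooth vector field $v$ on it \emph{descending} if
\begin{itemize}
\item it has a singular point $o\in\Sigma\times\{0\}$, and $\dot w<0$ at all other points;
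\item exactly one orbit leaves $o$;
\item in the case $\Sigma=\bbR^{N-1}$, the slope $dx/dw$ is bounded on each set $\{|x|\ge1,\ |w|\le\mathrm{const}\}$.
\end{itemize}
Let $S(v)\subset\Sigma$ be the trace on the level $w=1$ of the orbits that enter $o$.

\begin{lemma}\label{lem-desc}
Let $v,v'$ be descending fields. Every homeomorphism $h$ of $\Sigma\times\{1\}$ with $h(S(v))=S(v')$ extends to an orbital topological equivalence that preserves $w$.
\end{lemma}
\begin{proof}
Nonsingular orbits are graphs over intervals of $w$. An orbit can fail to continue through a level only by tending to $o$. Let $\gamma$ consist of $o$ and the orbit that leaves it. Assign to each point outside $\gamma$ the trace of its orbit on the level $1$, together with its own coordinate $w$. This is a homeomorphism of the complement of $\gamma$ onto
$$\{(x,w)\in\Sigma\times I\mid w>0\text{ or }x\notin S(v)\}.$$
Thus $h\times\mathrm{id}$ defines an equivalence $H$ between the complements of $\gamma$ and $\gamma'$. Extend it by the bijection $\gamma\to\gamma'$ that preserves $w$.

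Let $p_j\to p\in\gamma$. The sequence $H(p_j)$ is relatively compact; for $\Sigma=\bbR^{N-1}$ this follows from the bound on slopes. A limit point outside $\gamma'$ would be sent to $p$ by $H^{-1}$, which is impossible. So every limit point lies on $\gamma'$ at the level of $p$, and hence equals $H(p)$. Thus $H$ is continuous. The same argument applies to $H^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-family}]
The ``only if'' parts follow from Lemma \ref{lem-nec}. Let $K\cong K'$.

The field $P_{\mu(K)}$ is descending, by Proposition \ref{prop-funnel}(b) and because $W\ge r^{2B'}$ dominates the $x$-component of \eqref{eq-V} for $r\ge1$ and bounded $w$. Any germ $v$ of type $K$ is represented by a descending field $\beta v-(1-\beta)\partial_w$, where $\beta$ is a bump function with small support that equals $1$ near $0$. So it suffices to consider descending fields $v,v'$ on $\bbR^N$ whose germs have types $K,K'$.

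Follow the embeddings of Proposition \ref{prop-funnel}(a) by the correspondence maps to the level $1$. We get orientation-preserving embeddings $e,e'\colon\bbR^{N-1}\to\bbR^{N-1}$ with $S(v)=e(S_K)$ and $S(v')=e'(S_{K'})$. Let $h$ be given by Lemma \ref{lem-amb}. Proposition \ref{prop-disc}, applied to $e$ and $e'\circ h$, gives a homeomorphism of $\bbR^{N-1}$ that maps $S(v)$ onto $S(v')$. Lemma \ref{lem-desc} completes the proof.
\end{proof}

\section{Genericity of nonclassifiable families}

The following statement implies Theorem \ref{th-main}, by the results quoted in Sec.~\ref{sec-prelim}.

\begin{theorem}\label{th-gen}
Let $d\ge1$, and let $M$ be a closed manifold of dimension $N\ge3d+4$. For all sufficiently large $p$, there is a $p$-parameter family $v^*_\alpha$ on $M$, affine in $\alpha$, with the following property. For every family $v_\alpha$ that is sufficiently $C^{J+1}$-close to it, the relation $\cong$ on $\cK_d$ is Borel reducible to the relation $v_\alpha\sim v_{\alpha'}$.
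\end{theorem}
\begin{proof}
\textbf{Construction of the family.}
Let $v^0$ be a Morse--Smale gradient field on $M$ \cite{Sm}. It is structurally stable: every $C^1$-close field is equivalent to it by a homeomorphism that is $C^0$-close to the identity \cite{PS,Rob}.

Take a small closed ball around a sink, with boundary $\Sigma$ transverse to $v^0$. Let $M_+$ be the closure of its complement. The flow splits the ball into a shell $M_0=\Sigma\times[-1,1]$, on which $v^0=-\partial_w$, and a smaller ball $M_-$. We identify $\Sigma$ with $\Sigma\times\{1\}=\partial M_+$. The orbits that come from sources fill an open dense subset of $\Sigma$. Choose an open disc $\mathcal D\subset\Sigma$ whose closure lies in the unstable manifold of one source, and identify $\mathcal D$ with $\bbR^{N-1}$. This gives coordinates $(x,w)$ on $\mathcal D\times(-1,1)$, with origin $o$.

Let $0\le\beta\le1$ be a smooth function with compact support in this chart that equals $1$ near $o$. Identify $\bbR^p$ with the space of polynomial vector fields of degree at most $J$. (For larger $p$, add dummy parameters.) Let $U$ be a closed ball whose interior contains all $P_\mu$, $\mu\in[1,2]$. Put
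$$v^*_\alpha=(1-\beta)v^0+\beta\alpha,\qquad\alpha\in U.$$

\textbf{Finding germs of type $K$.}
Let $v_\alpha$ be $C^{J+1}$-close to $v^*_\alpha$. The map that sends $\alpha$ to the $J$-jet of $v_\alpha$ at $o$ is $C^1$-close to the identity. So there is a continuous curve $\alpha(\mu)$, $\mu\in[1,2]$, uniformly close to $P_\mu$, such that the $J$-jet of $v_{\alpha(\mu)}$ is $P_\mu$. We show that $K\mapsto\alpha(\mu(K))$ is the required reduction. Write $v_K=v_{\alpha(\mu(K))}$.

The $w$-component of $v^*_{P_\mu}$ on $M_0$ does not depend on $\mu$ and is at most $-c\operatorname{dist}(\cdot,o)^{J+1}$. The difference $v_{\alpha(\mu)}-v^*_{P_\mu}$ is $C^{J+1}$-small and has zero $J$-jet at $o$. Hence $v_K$ satisfies $\dot w<0$ on $M_0\setminus\{o\}$. Its germ at $o$ has type $K$, so $v_K$ is descending on $M_0$. Outside the support of $\beta$, it is $C^1$-close to $v^0$, uniformly in $K$. In particular, all its other singular points are hyperbolic.

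The number of orbits that leave a hyperbolic singular point is $0$, $2$ or infinite. So any equivalence between $v_K$ and $v_{K'}$ fixes $o$. By Lemma \ref{lem-nec}, $v_K\sim v_{K'}$ implies $K\cong K'$.

\textbf{Constructing the equivalence.}
Let $K\cong K'$. Modify $v_K$ and $v_{K'}$ inside $M_0$, away from its boundary, to get fields that are $C^1$-close to $v^0$. The modified fields are equivalent by a homeomorphism $H$ close to the identity. The set $H(\Sigma)$ is close to $\Sigma$ and meets each nonsingular orbit in the basin of the sink exactly once. So it is the graph of a small continuous function over $\Sigma$ in flow coordinates. Sliding along orbits in a collar, we arrange that $H(\Sigma)=\Sigma$. Then $H$ restricts to an equivalence between $v_K$ and $v_{K'}$ on $M_+$, still close to the identity.

By Proposition \ref{prop-funnel}(a), we have $S(v_K)=e(S_K)$ and $S(v_{K'})=e'(S_{K'})$ for orientation-preserving embeddings $e,e'\colon\bbR^{N-1}\to\Sigma$. Their images lie in a fixed compact subset of $\mathcal D$, because orbits in $M_0$ are almost vertical outside the support of $\beta$. Thus $H\circ e$ is also an orientation-preserving embedding into $\mathcal D$. By Lemma \ref{lem-amb} and Proposition \ref{prop-disc}, there is a compactly supported homeomorphism $h$ of $\mathcal D$ with
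$$h(H(S(v_K)))=S(v_{K'}).$$
Extend $h$ over the backward $v_{K'}$-orbits of $\mathcal D$ so that it commutes with the flow, and by the identity elsewhere in $M_+$. These backward orbits converge uniformly to a source, so the extension is a homeomorphism of $M_+$. It maps orbits of $v_{K'}$ to orbits of $v_{K'}$.

Now $h\circ H$ is an equivalence on $M_+$ that maps $S(v_K)$ onto $S(v_{K'})$. By Lemma \ref{lem-desc}, it extends over $M_0$. In $M_-$ all orbits converge uniformly to the sink, so the equivalence extends over $M_-$ by requiring it to conjugate the flows. Hence $v_K\sim v_{K'}$.

This equivalence is homotopic to the identity. Indeed, $H$ and $h$ are homotopic to the identity as maps of the pair $(M_+,\Sigma)$. For $H$ this holds because it is close to the identity, and for $h$ it follows from the Alexander trick in $\mathcal D$. The homotopy extends over the ball $M_0\cup M_-$, since a ball is contractible.
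\end{proof}

\section{Analytic vector fields}

\begin{proof}[Proof of Theorem \ref{th-an}]
Apply Theorem \ref{th-gen} with $d=1$. The family $v^*_\alpha$ is affine in $\alpha$, so it is determined by $p+1$ smooth vector fields. On a closed real-analytic manifold, analytic vector fields are dense in the $C^{J+1}$ topology, by the analytic embedding theorem \cite{Gr} and polynomial approximation. On $T^N$, trigonometric polynomial fields are dense. Replace the $p+1$ fields by sufficiently close approximations of the required kind. The resulting family satisfies the conclusion of Theorem \ref{th-gen}. It lies in the linear span of the approximating fields, so orbital topological equivalence on this span is not Borel.
\end{proof}

\end{document}
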